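# Holomorphic 2-Forms of Corank One and Symplectic Varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

Every holomorphic 1-form on a projective manifold comes from an abelian variety through the Albanese map. Campana and Peternell [CP00] asked what should replace this for 2-forms. Their Question 1.2 is whether a 2-form on a threefold is always, after a finite cover, a sum of forms pulled back from surfaces, tori and symplectic manifolds. They studied it in Kodaira dimension at most two and left threefolds of general type open.

They also noticed that a smooth hypersurface in a symplectic fourfold carries a 2-form without zeroes. This gives many such forms on threefolds of general type, whereas a 1-form on a variety of general type always has a zero [LZ05], [PS14]. Hao and Schreieder, who classified the threefolds with a nowhere vanishing 1-form, inferred from these examples that a classification for 2-forms is probably impossible [HS21, §1.4].

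We show that in general type there are no other examples, provided the symplectic variety may be singular away from the hypersurface. This holds in every odd dimension. Let $X$ be a projective manifold of dimension $2n-1\geq 3$, and let $\omega$ be a 2-form of rank $2n-2$ at every point.

(a) If $X$ is of general type, then $X$ is a hypersurface in an essentially unique projective symplectic variety $M$, and $\omega$ is the restriction of the symplectic form. The same holds if $K_X$ is semiample and $\kappa(X)\geq 3$. It fails for $\kappa(X)=2$.

(b) A threefold of general type with a nowhere vanishing 2-form is, up to finite étale cover, a divisor in one of four kinds of fourfolds. Together with a theorem of Tankeev, this answers the question of Campana and Peternell for all nowhere vanishing 2-forms on projective threefolds, with isolated singularities allowed on the symplectic targets.

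(c) $M$ has a universal property of Albanese type. Every projective manifold containing $X$ as an ample divisor maps rationally to $M$, and the extension of $\omega$ to it is the pull-back of the symplectic form.

For 2-forms with zeroes on threefolds of general type the question remains open.

Sect. 2 contains the precise statements. Sections 3–5 construct $M$, and sections 6 and 7 prove (b) and (c). Sect. 8 proves an algebraization criterion which is used earlier but is independent of sections 4–7.

## 1. Examples and basic notions

We work over $\mathbf C$, and manifolds are connected. Throughout, $X$ is a projective manifold of dimension $d=2n-1\geq 3$. Holomorphic forms on $X$ are closed. The restriction of a form to a submanifold means its pull-back as a differential form.

**1.1 Definition.** A holomorphic 2-form $\omega$ on $X$ has *corank one* if $\omega^{n-1}$ has no zero. On a threefold this means that $\omega$ has no zero.

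The kernel of such a form is a line subbundle $F\subset T_X$, the *characteristic foliation*. The quotient $T_X/F$ is a symplectic vector bundle, so its determinant is trivial and
$$F\simeq K_X^{-1}.$$

**1.2 Definition** ([Be00]). A *symplectic variety* $(M,\sigma)$ is a normal projective variety with a nondegenerate holomorphic 2-form $\sigma$ on $M_{\rm reg}$ which extends holomorphically to a resolution. Such a variety has canonical singularities and $K_M\simeq\mathcal O_M$.

A finite cover is *quasi-étale* if it is étale in codimension one. We call $M$ *irreducible symplectic* if, on the regular part of every quasi-étale cover, the algebra of holomorphic forms is generated by the pull-back of $\sigma$.

**1.3 Examples.** (1) Let $M$ be a symplectic variety of dimension $2n$ and $X\subset M_{\rm reg}$ a smooth projective divisor. Then $\sigma|_X$ has corank one, and the normal bundle of $X$ is $K_X$. For $M$ a smooth fourfold this is [CP00, 1.3(3)].

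(2) If $M$ has isolated singularities, a general very ample divisor is of this kind and has ample canonical bundle. One can take $M=A/\pm1$, with $A$ an abelian variety of dimension $2n$.

**1.4 Vanishing theorems.** Let $L$ be a line bundle on a projective manifold $Y$. Besides the Kodaira–Akizuki–Nakano theorem we use the following results.

- (V1) (Kawamata–Viehweg, [La04, 4.3.7]) If $L$ is nef of numerical dimension $\nu$, then $H^i(Y,L^{-1})=0$ for $i<\nu$.
- (V2) (Bogomolov, [EV92, 6.9]) If $\kappa(L)>p$, then $H^0(Y,\Omega^p_Y\otimes L^{-1})=0$.
- (V3) (Kollár, [Ko86, 2.1]) If $f:Y\to B$ is a surjective morphism to a projective variety, then $R^if_*K_Y$ is torsion free. In particular it vanishes for $i>\dim Y-\dim B$.

They give the following standard Lefschetz theorem.

**1.5 Lemma.** *Let $Y$ be a normal projective variety and $X\subset Y_{\rm reg}$ a smooth divisor whose normal bundle is nef of numerical dimension $\nu\geq1$.*

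1. *If $Y$ is smooth, then $H^0(Y,\Omega^p_Y)\to H^0(X,\Omega^p_X)$ is bijective for $p<\nu$.*
2. *If $\pi:Y'\to Y$ is a generically finite surjective morphism from an irreducible projective variety, then $\pi^{-1}(X)$ is connected.*

**Proof.** The divisor $X$ is nef of numerical dimension at least $\nu+1$. In (1), (V1) gives $H^i(Y,\mathcal O(-X))=0$ for $i\leq\nu$. Hence $H^p(\mathcal O_Y)\simeq H^p(\mathcal O_X)$ for $p<\nu$, and we conclude by Hodge symmetry. In (2) we may assume $Y'$ smooth. Then $H^1(Y',\mathcal O(-\pi^*X))=0$ by (V1), so $\pi^*X$ is connected. ∎

**1.6 Example.** Let $C_1,C_2$ be curves of genus 2, and let $\alpha_i,\beta_i$ be a basis of $H^0(K_{C_i})$. Let $E$ be an elliptic curve with 1-form $dz$, and $(A,\sigma_A)$ a symplectic abelian variety of dimension $2n-4$. Since $\alpha_i$ and $\beta_i$ have no common zero, the form
$$\omega=\alpha_1\wedge\alpha_2+(\beta_1+\beta_2)\wedge dz+\sigma_A$$
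has corank one on $X=C_1\times C_2\times E\times A$ (compare [CP00, 1.3(1)]). Here $K_X$ is semiample, $\kappa(X)=2$ and $q(X)=2n+1$.

Suppose $X$ were a divisor in the regular part of a symplectic variety $M$. By 1.5 a resolution of $M$ would have irregularity $2n+1$. This is impossible for a manifold of dimension $2n$ and Kodaira dimension zero [Ka81].

## 2. Statement of the main results

**2.1 Theorem.** *Let $\omega$ be a 2-form of corank one on a projective manifold $X$ of dimension $2n-1\geq3$. Assume that $X$ is of general type or, more generally, that $K_X$ is semiample and $\kappa(X)\geq3$. Then there are a symplectic variety $(M,\sigma)$ of dimension $2n$, with $\mathbf Q$-factorial terminal singularities, and an embedding $X\subset M_{\rm reg}$ such that $\omega=\sigma|_X$.*

*Let $(M',\sigma')$ be any symplectic variety of dimension $2n$ with $X\subset M'_{\rm reg}$ and $\omega=\sigma'|_X$. Then there is a unique birational map $M\dashrightarrow M'$ which is an isomorphism between neighbourhoods of $X$, is the identity on $X$, and pulls $\sigma'$ back to $\sigma$.*

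By 1.6 the bound $\kappa(X)\geq3$ is sharp. We shall see in 5.1 that $K_X$ is nef as soon as $\kappa(X)\geq0$. So the abundance conjecture, whose proof has been announced in [OAI26], makes the semiampleness assumption superfluous. We do not use this.

**2.2 Corollary.** *Suppose that $K_X$ is ample and $\omega$ has corank one. Then there is a symplectic variety $(M,\sigma)$, unique up to isomorphism over $X$, which contains $X$ as an ample divisor in its regular part and satisfies $\omega=\sigma|_X$. Its singularities are isolated.*

*In particular, two projective hyperkähler manifolds of dimension at least four with isomorphic smooth ample divisors are isomorphic.*

Thus the existence of a 2-form of corank one characterises, among canonically polarised manifolds, the smooth ample divisors in regular parts of symplectic varieties. The analogous problem for curves on K3 surfaces is the subject of Wahl's conjecture, see [ABS17].

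**2.3 Corollary.** *In the situation of 2.1, some finite étale cover $X'$ of $X$ is a divisor in the regular part of a product*
$$A\times Z_1\times\dots\times Z_k,$$
*with $A$ an abelian variety and the $Z_j$ irreducible symplectic varieties with terminal singularities. The pull-back of $\omega$ to $X'$ is the sum of the pull-backs of symplectic forms on the factors. Moreover*
$$q(X)\leq 2n,\qquad h^{2,0}(X)\leq n(2n-1).$$

For instance, on a threefold of general type with $q>4$ or $h^{2,0}>6$, every 2-form has a zero.

**2.4 Theorem.** *For a smooth projective threefold $X$ of general type the following are equivalent.*

1. *$X$ carries a 2-form without zeroes.*
2. *$X$ carries a 2-form with finitely many zeroes, and $c_3(X)=c_1(X)c_2(X)$.*
3. *$X$ is a divisor in the regular part of a symplectic fourfold.*

*If they hold, a finite étale cover of $X$ is a nef and big divisor in the regular part of one of the following:*

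- *an abelian fourfold;*
- *the product of an abelian surface and a K3 surface;*
- *the product of two K3 surfaces;*
- *an irreducible symplectic fourfold with isolated singularities.*

**2.5 Corollary.** *Let $\omega$ be a nowhere vanishing 2-form on a smooth projective threefold. After a finite cover, $\omega$ is a sum of pull-backs of 2-forms under rational maps to surfaces, abelian varieties and irreducible symplectic fourfolds with isolated singularities.*

The new case of 2.5 is that of general type. There the cover is étale and the maps are morphisms.

**2.6 Theorem.** *Let $X\subset(M,\sigma)$ be as in 2.1 or 2.2. Let $Y$ be a projective manifold containing $X$ as an ample divisor. Then the identity of $X$ extends uniquely to a rational map $\varphi:Y\dashrightarrow M$ which is regular along $X$. The form $\varphi^*\sigma$ is the only holomorphic 2-form on $Y$ restricting to $\omega$.*

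This has a consequence in even dimension.

**2.7 Corollary.** *Let $\eta$ be a holomorphic 2-form on a projective manifold $Y$ of dimension $2n\geq 4$ with $K_Y$ nef. Suppose that the restriction of $\eta$ to some smooth ample divisor $X$ has corank one. Then $\eta=\varphi^*\sigma$ for a rational map $\varphi$ to a symplectic variety of dimension $2n$. If moreover $X$ is the zero divisor of $\eta^n$, then $\varphi$ is a finite morphism of degree two.*

We indicate the proof of 2.1. In real symplectic geometry, Gotay [Go82] embeds every closed 2-form of constant rank in a germ of symplectic manifold, using a complement to the kernel. A holomorphic complement need not exist, so we glue local formal models instead. The obstructions lie in the groups $H^2(X,K_X^{-m})$, which vanish when $\kappa(X)\geq3$.

The resulting formal neighbourhood of $X$ has normal bundle $K_X$. We show that it comes from a projective manifold, by methods going back to Hartshorne [Ha68] and Hironaka–Matsumura [HM68]. For this we must prove that the Iitaka fibration of $X$ contracts no divisor to a point. Then $\omega$ extends by the Lefschetz theorem, and the minimal model program removes the divisor where the extension degenerates.

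Characteristic foliations on hypersurfaces in a *given* symplectic manifold have been studied by Hwang–Viehweg [HV10], Amerik–Campana [AC17] and Abugaliev [Ab21], among others. As far as we know, the existence of the ambient variety has not been proved before in any dimension $\geq3$.

## 3. Formal symplectic neighbourhoods

In this section $\omega$ has corank one, and we use the classical topology.

**3.1 Definition.** A *formal neighbourhood* $\mathfrak X$ of $X$ is a sheaf of $\mathbf C$-algebras $\mathcal O_{\mathfrak X}$ on $X$ with a surjection onto $\mathcal O_X$, locally isomorphic to $\mathcal O_X[[t]]\to\mathcal O_X$.

We write $I$ for the kernel and $X_m$ for the complex space $(X,\mathcal O_{\mathfrak X}/I^m)$. The *normal bundle* is $(I/I^2)^{-1}$. Line bundles on $\mathfrak X$ and morphisms from $\mathfrak X$ are compatible systems of such objects on the $X_m$. Differential forms are locally polynomials in $dz_1,\dots,dz_d,dt$ with coefficients in $\mathcal O_X[[t]]$.

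A *symplectic neighbourhood* of $(X,\omega)$ is a formal neighbourhood with a closed nondegenerate 2-form $\Omega$ restricting to $\omega$. Isomorphisms are required to preserve $\Omega$ and to induce the identity on $\mathcal O_X$. The same definitions apply to open subsets of $X$.

We use the formal Poincaré lemma. A closed form $\alpha$ on $\mathcal O_U[[t]]$ whose restriction to $U$ is zero satisfies
$$\alpha=d\beta,\qquad \beta=\int_0^t\iota_{\partial/\partial t}\,\alpha\;dt. \tag{3.1.1}$$

**3.2 Lemma.** *Let $U\subset X$ be open, and let $x\in\mathcal O(U)$ be such that $dx|_F$ has no zero. Then $\Omega_0=\omega+dt\wedge dx$ makes $\mathcal O_U[[t]]$ a symplectic neighbourhood of $(U,\omega)$. Every symplectic neighbourhood of the form $(\mathcal O_U[[t]],\Omega)$ is isomorphic to this one.*

**Proof.** Write $\Omega\equiv\omega+dt\wedge a \pmod t$, with $a$ a 1-form on $U$. Then $\Omega^n\equiv n\,\omega^{n-1}\wedge dt\wedge a \pmod t$. So $\Omega$ is nondegenerate exactly when $a|_F$ has no zero. This proves the first claim.

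For the second we use Moser's method. After multiplying $t$ by a unit of $\mathcal O(U)$, we may assume that $b=a-dx$ vanishes on $F$. By (3.1.1),
$$\Omega-\Omega_0=d\beta,\qquad \beta\equiv tb \pmod{t^2}.$$
The forms $\Omega_s=\Omega_0+s\,d\beta$ satisfy $\Omega_s^n\equiv\Omega_0^n\pmod t$. Hence they are nondegenerate, and their inverses are polynomial in $s$ modulo each power of $t$.

Define the vector field $\xi_s$ by $\iota_{\xi_s}\Omega_s=-\beta$. Its coefficients are divisible by $t$. Evaluating this equation on a local generator $v$ of $F$ gives
$$\xi_s(t)\,dx(v)\equiv-t\,b(v)=0\pmod{t^2}.$$
So $\xi_s(I^j)\subset I^{j+1}$ for all $j\geq0$. Therefore successive integration solves the equation
$$\frac{d}{ds}g_s^*=g_s^*\circ\xi_s,\qquad g_0={\rm id},$$
in finitely many steps modulo each power of $t$. The $g_s^*$ are algebra automorphisms inducing the identity on $\mathcal O_U$. Finally
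$$\frac{d}{ds}\,g_s^*\Omega_s=g_s^*(d\iota_{\xi_s}\Omega_s+d\beta)=0,$$
so $g_1^*\Omega=\Omega_0$. ∎

On a symplectic neighbourhood, let $\xi_h$ be the Hamiltonian vector field of a function $h$, defined by $\iota_{\xi_h}\Omega=dh$. If $h\in I$, then along $X$ the field $\xi_h$ is orthogonal to $T_X$, so it lies in $F$. The map $h\mapsto\xi_h$ thus induces isomorphisms
$$I/I^2\simeq F,\qquad I^m/I^{m+1}\simeq F^m. \tag{3.2.1}$$
They are compatible with all isomorphisms of symplectic neighbourhoods. In particular the normal bundle is $K_X$.

**3.3 Lemma.** *Let $\mathcal G$ be the sheaf of automorphisms of a symplectic neighbourhood. The map $h\mapsto\exp\xi_h$ is a bijection $I^2\to\mathcal G$. For $m\geq2$ the image $\mathcal G^m$ of $I^m$ is a normal subgroup, and $\mathcal G^m/\mathcal G^{m+1}\simeq F^m$ is central in $\mathcal G/\mathcal G^{m+1}$.*

**Proof.** For $h=t^mu$ we have $\xi_h=mt^{m-1}u\,\xi_t+t^m\xi_u$, and $\xi_t(t)=0$. Hence
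$$\xi_h(I^j)\subset I^{j+m-1}\qquad(h\in I^m,\ j\geq0). \tag{3.3.1}$$
So for $h\in I^2$ the exponential converges and is an automorphism. It determines $\xi_h$, and hence $h$.

Conversely, let $g$ be an automorphism. By (3.2.1) it acts trivially on every $I^j/I^{j+1}$. So $\xi=\log g^*$ is a derivation with $\xi(I^j)\subset I^{j+1}$. Modulo any power of $I$, the pull-back of $\Omega$ by $\exp(s\xi)$ is polynomial in $s$. It equals $\Omega$ for integral $s$, so the Lie derivative of $\Omega$ along $\xi$ is zero.

Thus $\iota_\xi\Omega$ is a closed 1-form with coefficients in $I$. By (3.1.1) it equals $dh$ for a unique $h\in I^2$, and $g=\exp\xi_h$.

The group law on $\mathcal G$ corresponds to the Campbell–Hausdorff product for the Poisson bracket on $I^2$. By (3.3.1), $\{I^2,I^m\}\subset I^{m+1}$. This gives the remaining claims. ∎

**3.4 Theorem.** *If $H^2(X,K_X^{-m})=0$ for all $m\geq2$, then $(X,\omega)$ has a symplectic neighbourhood. If $H^0(X,K_X^{-m})=H^1(X,K_X^{-m})=0$ for all $m\geq 2$, then between any two there is exactly one isomorphism.*

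**Proof.** (1) Choose a finite cover of $X$ by Stein open sets $U_i$ carrying functions $x_i$ as in 3.2. Let $\mathfrak U_i$ be the corresponding models. By 3.2 there are isomorphisms $g_{ij}:\mathfrak U_j\to\mathfrak U_i$ over $U_i\cap U_j$, with $g_{ii}={\rm id}$ and $g_{ji}=g_{ij}^{-1}$. Put
$$c_{ijk}=g_{ij}g_{jk}g_{ki}.$$

Suppose that all $c_{ijk}$ lie in $\mathcal G^m$. For $m=2$ this is automatic. We have
$$c_{ijk}\,c_{ikl}=(g_{ij}c_{jkl}g_{ij}^{-1})\,c_{ijl}.$$
By (3.2.1) and 3.3, the classes of the $c_{ijk}$ therefore form an alternating Čech 2-cocycle with values in $F^m=K_X^{-m}$. By assumption it is the coboundary of an alternating cochain $(b_{ij})$.

For $i<j$, lift $b_{ij}$ to a section $h_{ij}$ of $I^m$ on $\mathfrak U_i$. Replace $g_{ij}$ by $\exp(-\xi_{h_{ij}})\,g_{ij}$, and $g_{ji}$ by the inverse. The new $c_{ijk}$ lie in $\mathcal G^{m+1}$.

By (3.3.1) these successive corrections converge $I$-adically. In the limit $c_{ijk}={\rm id}$, and the $\mathfrak U_i$ glue.

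(2) Two symplectic neighbourhoods admit isomorphisms $\phi_i$ over the members of a sufficiently fine finite Stein cover, by 3.2. If all $\phi_i^{-1}\phi_j$ lie in $\mathcal G^m$, their classes form a 1-cocycle with values in $F^m$. It is a coboundary, so we can correct the $\phi_i$ by elements of $\mathcal G^m$ to make all $\phi_i^{-1}\phi_j$ lie in $\mathcal G^{m+1}$. In the limit the $\phi_i$ glue.

Finally $H^0(X,F^m)=0$ for all $m\geq 2$ implies that $\mathcal G$ has no nontrivial global section. ∎

## 4. The Iitaka fibration

The next result is needed only when $K_X$ is not ample. The use of (V3) together with the conjugate of the 2-form is modelled on Matsushita's proof that Lagrangian fibrations are equidimensional [Ma00].

**4.1 Proposition.** *Suppose that $X$ carries a 2-form $\omega$ of corank one, that $K_X$ is semiample and that $\kappa(X)\geq3$. Then the Iitaka fibration $f:X\to B$ contracts no divisor to a point.*

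**Proof.** Let $D$ be a prime divisor such that $f(D)$ is a point. Then $K_X|_D$ is a torsion line bundle.

(1) *$D$ is invariant under $F$.* Let $H$ be ample. We have $K_X^2\cdot H^{d-2}>0$ and $K_X\cdot D\cdot H^{d-2}=0$. The Hodge index theorem gives $D^2\cdot H^{d-2}<0$.

The natural map $F|_D\to\mathcal O_D(D)$ is a section of $K_X\otimes\mathcal O_D(D)$. This bundle has negative $H$-degree, so the section is zero. Hence local sections of $F$ preserve the ideal of $D$.

(2) Take a finite étale cover of $D$ which trivialises $F|_D$. By (1), the trivialisation defines a vector field on this cover. Its flow preserves the irreducible components and lifts to a functorial resolution $Z$ of one of them [Ko07, Ch. 3].

We obtain a projective manifold $Z$, a morphism $\rho:Z\to X$ generically finite onto $D$, and a holomorphic vector field $v$ on $Z$, such that $d\rho(v)$ is a nowhere vanishing section of $\rho^*F$.

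(3) Let $\theta$ be a Kähler form on $X$. Contracting $\theta$ with sections of $F$ gives a $\bar\partial$-closed $(0,1)$-form $\theta_F$ with values in $F^{-1}\simeq K_X$. Consider
$$c=[\bar\omega^{\,n-2}\wedge\theta_F]\in H^{d-2}(X,K_X).$$
Since $\dim B\geq3$, (V3) gives $R^{d-2}f_*K_X=0$. So $c$ vanishes on the preimage of a Stein neighbourhood of the point $f(D)$. In particular $\rho^*c=0$.

(4) We show that on the contrary $\rho^*c\neq0$. In the trivialisation given by $v$,
$$\rho^*c=[\rho^*\bar\omega^{\,n-2}\wedge\gamma]\in H^{d-2}(Z,\mathcal O_Z),\qquad\gamma=\iota_v\rho^*\theta.$$
By Hodge theory, $\gamma=\bar\alpha+\bar\partial u$ with $\alpha$ a holomorphic 1-form and $u$ a smooth function on $Z$. The holomorphic function $\alpha(v)$ is constant. We claim that it is not zero.

Otherwise $\bar\partial u(\bar v)=\gamma(\bar v)$. The right side is $\sqrt{-1}$ times a positive function, because $d\rho(v)$ has no zero. Pull $u$ back along an integral curve $\mathbf C\to Z$ of $v$. We get a bounded function $\psi$ on $\mathbf C$ with ${\rm Im}(\partial\psi/\partial\bar z)\geq\varepsilon>0$. By Stokes' theorem,
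$$2\pi\varepsilon R^2\leq\Big|\oint_{|z|=R}\psi\,dz\Big|\leq2\pi R\,\sup|\psi|.$$
This is absurd for large $R$, and the claim follows.

The restriction of $\omega$ to a hyperplane in a tangent space has rank at least $2n-4$. So $\rho^*\omega^{n-2}\neq0$. Since $\iota_v\rho^*\omega=0$, we get
$$\iota_v(\rho^*\omega^{n-2}\wedge\alpha)=\alpha(v)\,\rho^*\omega^{n-2}\neq0.$$
Thus $\rho^*c$ is represented by the conjugate of a nonzero holomorphic form, and so it is nonzero. This contradicts (3). ∎

## 5. Construction of the symplectic variety

**5.1 Lemma.** *Suppose that $X$ carries a 2-form of corank one. If $\kappa(X)\geq0$, then $K_X$ is nef. If $X$ is of general type, then $K_X$ is semiample.*

**Proof.** If $K_X\cdot C<0$ for a curve $C$, then $F|_C$ is ample. A regular foliation which is ample on a curve has only rationally connected leaves (Bogomolov–McQuillan; see [KST07, Theorems 1 and 2]). Then $X$ is uniruled, contradicting $\kappa(X)\geq0$. The second claim follows from the base point free theorem. ∎

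**5.2 Proof of 2.1: existence.** By 5.1 we may assume that $K_X$ is semiample and $\kappa(X)\geq3$. Then (V1) gives
$$H^i(X,K_X^{-m})=0\qquad(i\leq2,\ m\geq1). \tag{5.2.1}$$

(1) By 3.4 there is a symplectic neighbourhood $(\mathfrak X,\Omega)$ of $(X,\omega)$, and its normal bundle is $K_X$. By 4.1 and Theorem 8.1, $\mathfrak X$ is the formal completion of a projective manifold $Y$ of dimension $2n$ along a copy of $X$.

(2) By 1.5, $\omega$ is the restriction of a holomorphic 2-form $\sigma$ on $Y$. Along $X$, both $\sigma$ and $\Omega$ define sections of the vector bundle $\Omega^2_Y\otimes\mathcal O_X$. They have the same image in the sequence
$$0\to\Omega^1_X\otimes K_X^{-1}\to\Omega^2_Y\otimes\mathcal O_X\to\Omega^2_X\to0.$$
By (V2) the sheaf on the left has no nonzero section. So $\sigma$ and $\Omega$ agree at every point of $X$, and $\sigma$ is nondegenerate there. Hence $E={\rm div}(\sigma^n)$ is an effective canonical divisor disjoint from $X$.

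(3) Run a $K_Y$-minimal model program with scaling of an ample divisor [BCHM10]. It consists of birational steps, since $K_Y$ is effective. At each step the contracted curves have negative intersection with the strict transform of $E$, so they lie in its support.

Therefore $Y\setminus{\rm Supp}\,E$ embeds as an open set in each model. On each model the divisor of $\sigma^n$ is the strict transform of $E$, and it is disjoint from $X$.

We now use a standard argument, see [Fu11, 2.3]. By [BCHM10], either the program ends with a nef canonical class, or from some point on it consists of flips whose scaling constants tend to zero. In both cases we reach a $\mathbf Q$-factorial terminal model $M$ on which $K_M$ is a limit of movable classes. In the second case this holds because the strict transform of a nef class under a sequence of flips is such a limit.

(4) Let $E_M\sim K_M$ be the strict transform of $E$, and let $H$ be ample on $M$. Two effective divisors without common component intersect nonnegatively. Passing to the limit gives $E_M^2\cdot H^{d-1}\geq0$. On the other hand,
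$$X\cdot E_M\cdot H^{d-1}=0,\qquad X^2\cdot H^{d-1}=K_X\cdot (H|_X)^{d-1}>0.$$
If $E_M\neq0$, the Hodge index theorem on a general complete intersection surface gives $E_M^2\cdot H^{d-1}<0$. Hence $E_M=0$.

So $\sigma$ is nondegenerate on $M_{\rm reg}$. It extends to every resolution of $M$, because these are birational to $Y$. Thus $(M,\sigma)$ is the required symplectic variety. ∎

**5.3 Proof of 2.1: uniqueness.** The completions of $M$ and $M'$ along $X$ are symplectic neighbourhoods of $(X,\omega)$. By (5.2.1) and 3.4 there is exactly one isomorphism between them. By Proposition 8.2, this isomorphism and its inverse are induced by rational maps which are regular along $X$. These maps are inverse to each other and respect the symplectic forms, since this is so on the completions. They are determined by their completions. ∎

**5.4 Proof of 2.2.** Let $M$ be any symplectic variety with $X\subset M_{\rm reg}$ a divisor and $\sigma|_X=\omega$. One exists by 2.1. The divisor $X$ is nef and big, and $K_M$ is trivial. By the base point free theorem, the multiples of $X$ define a birational contraction $M\to M_0$.

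A contracted curve which meets $X$ must lie in $X$. This is impossible, since the normal bundle $K_X$ is ample. So $M\to M_0$ is an isomorphism near $X$. Then $M_0$ is a symplectic variety, and $X$ is an ample divisor in its regular part. The singular locus of $M_0$ misses $X$, so it is finite.

By 2.1, two such varieties contain isomorphic Zariski neighbourhoods of $X$. The complements of these neighbourhoods are finite. Hence the two varieties have the same ring $\bigoplus_kH^0(\mathcal O(kX))$, and they are isomorphic.

If $X$ is a smooth ample divisor in two hyperkähler manifolds, then $h^{2,0}(X)=1$ by 1.5. After scaling, the two symplectic forms have the same restriction to $X$, and uniqueness applies. ∎

**5.5 Remark.** Singularities cannot be avoided in 2.1. Take $X\subset A/\pm1$ as in 1.3(2). If $(X,\omega)$ were a hypersurface in a smooth symplectic variety, 5.4 would give a crepant resolution of $A/\pm1$. There is none, because $A/\pm1$ is singular, $\mathbf Q$-factorial and terminal.

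## 6. Decomposition, and the case of threefolds

We use the singular Beauville–Bogomolov theorem [HP19, Theorem 1.5], which builds on work of Druel and of Greb–Guenancia–Kebekus. It says that a projective variety with canonical singularities and trivial canonical class has a quasi-étale cover which is a product of an abelian variety, irreducible symplectic varieties and Calabi–Yau varieties. The Calabi–Yau factors have dimension at least three and have no 1-forms or 2-forms on their regular parts.

**6.1 Proof of 2.3.** Let $M$ be as in 2.1, and let $M'\to M$ be such a cover. Only the abelian factor $A$ has 1-forms. So the pull-back of $\sigma$ is a sum of forms on the factors. It is nondegenerate, hence there is no Calabi–Yau factor. Since $M$ is terminal, so are $M'$ and its factors.

By purity of the branch locus, the cover is étale over $M_{\rm reg}$. The preimage $X'$ of $X$ is therefore étale over $X$, and it is connected by 1.5(2).

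Put $a=\dim A$, so that $a+2k\leq 2n$. Applying 1.5(1) on a resolution of $M'$ gives
$$q(X)\leq q(X')\leq a\leq 2n,\qquad h^{2,0}(X)\leq h^{2,0}(X')\leq\binom a2+k\leq\binom{2n}2.\qquad ∎$$

**6.2 Proof of 2.4.** Conditions (1) and (3) are equivalent by 2.1 and 1.3(1). If a 2-form has finitely many zeroes, their number, counted with positive multiplicities, is
$$c_3(\Omega^2_X)=c_3(T_X\otimes K_X)=c_3(X)-c_1(X)c_2(X)$$
(compare [LZ05, §4]). So (1) and (2) are equivalent.

The list follows from 2.3. A terminal irreducible symplectic surface is a K3 surface, and the singular locus of a terminal symplectic variety has codimension at least four [Na01]. The divisor $X'$ is nef and big because its normal bundle $K_{X'}$ is. ∎

**6.3 Proof of 2.5.** If $X$ is of general type, apply 2.3 and 2.4.

If $\kappa(X)\leq2$, Tankeev [Ta11] proved the Lefschetz standard conjecture for $X$. So the inverse of the Lefschetz map $H^2(X,\mathbf Q)\to H^4(X,\mathbf Q)$ is induced by a cycle $\Lambda\in CH^2(X\times X)_{\mathbf Q}$. The claim follows from this by the usual trace argument, which we recall.

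Let $i:S\to X$ be a smooth hyperplane section, and let $\Gamma=\Lambda\circ i_*\in CH^2(S\times X)_{\mathbf Q}$. Then $\omega=\Gamma_*(\omega|_S)$. Write $\Gamma=\sum a_j\Gamma_j$ with irreducible threefolds $\Gamma_j$.

A component which does not dominate $X$ contributes a class of type $(2,0)$ supported on a proper subvariety, hence zero. The other components are generically finite over $X$ and act through the trace map.

Let $\pi:X'\to X$ be the normalisation of $X$ in a finite Galois extension containing the function fields of these components. The embeddings of $\mathbf C(\Gamma_j)$ in $\mathbf C(X')$ over $\mathbf C(X)$ give rational maps $g_{jl}:X'\dashrightarrow S$, and
$$\pi^*\omega=\sum_{j,l} g_{jl}^*(a_j\,\omega|_S).\qquad ∎$$

## 7. The universal property

Extending a map from an ample divisor order by order is a classical method, see [So76]. Here the symplectic form supplies the necessary vanishing.

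**7.1 Proof of 2.6.** Let $N$ be the normal bundle of $X$ in $Y$, and let $X_m$ be the infinitesimal neighbourhoods of $X$ in $Y$. Suppose that the inclusion $X\to M_{\rm reg}$ has been extended to $X_m$, with $m\geq1$. The obstruction to extending it to $X_{m+1}$ lies in $H^1(X,T_M|_X\otimes N^{-m})$. If it vanishes, the extensions form a torsor under the corresponding $H^0$.

The form $\sigma$ identifies $T_M|_X$ with $\Omega^1_M\otimes\mathcal O_X$. This gives an exact sequence
$$0\to K_X^{-1}\otimes N^{-m}\to T_M|_X\otimes N^{-m}\to\Omega^1_X\otimes N^{-m}\to0.$$
Here $N$ is ample, $K_X$ is nef and $d\geq3$. By the Kodaira–Akizuki–Nakano theorem, $H^0$ and $H^1$ vanish for both outer terms.

So the inclusion extends uniquely to the completion of $Y$ along $X$. By 8.2 this extension comes from a rational map $\varphi:Y\dashrightarrow M$ regular along $X$.

The map $\varphi$ lifts to a rational map to a resolution of $M$. Hence $\varphi^*\sigma$ is holomorphic on $Y$. It restricts to $\omega$, and it is the only such form by 1.5. ∎

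**7.2 Proof of 2.7.** The bundle $K_X=(K_Y+X)|_X$ is ample. Take $M$ as in 2.2 for $\omega=\eta|_X$. Then 2.6 gives $\eta=\varphi^*\sigma$.

Now let $X={\rm div}(\eta^n)$, and put $N=\mathcal O_Y(X)|_X$. Then $K_Y\sim X$ and $K_X\simeq N^2$. The map $\varphi$ is dominant, and its Jacobian vanishes to first order along $X$. Therefore
$$\varphi^*X=2X+R,$$
with $R$ effective and not containing $X$. Restricting to $X$ gives $\mathcal O(R)|_X\simeq K_X\otimes N^{-2}\simeq\mathcal O_X$. Since $X$ is ample, $R=0$.

Choose $k$ such that $kX$ is very ample on $M$. The system $\varphi^*|kX|$ contains the divisor $2kX$ and has no base point on $X$. So it is base point free, and $\varphi$ is a morphism. It is finite because $\varphi^*X$ is ample, and its degree is $2^{d+1}N^d/K_X^d=2$. ∎

## 8. An algebraization criterion for formal neighbourhoods

It remains to prove the two results on formal neighbourhoods used above. No 2-form occurs in this section. An *algebraization* of $\mathfrak X$ is a projective manifold which contains $X$ as a divisor and whose completion along $X$ is identified with $\mathfrak X$.

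**8.1 Theorem.** *Suppose that $K_X$ is semiample, that $\kappa(X)\geq3$, and that the Iitaka fibration contracts no divisor to a point. Then every formal neighbourhood of $X$ with normal bundle $K_X$ has an algebraization.*

**8.2 Proposition.** *Let $Y$ be a normal projective variety, and let $X\subset Y_{\rm reg}$ be a smooth divisor whose normal bundle is semiample and not torsion. Then every morphism from the completion $\widehat Y$ of $Y$ along $X$ to a projective variety $W$ is induced by a rational map $Y\dashrightarrow W$ which is regular along $X$.*

Proposition 8.2 is a form of the property G3 of [HM68]. We derive both statements from the following lemma, whose dimension count is the one of [Ha68].

**8.3 Lemma.** *Let $\mathfrak X$ be a formal neighbourhood of $X$ whose normal bundle $N$ is semiample and not torsion. Let $\phi:\mathfrak X\to\mathbf P^r$ be a morphism which embeds $X_2$. Then $\mathfrak X$ has an algebraization $Y$ with a morphism $Y\to\mathbf P^r$ inducing $\phi$.*

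**Proof.** (1) The map $\phi$ is given by sections $s_0,\dots,s_r$ of a line bundle $\mathcal H$ on $\mathfrak X$, and $H=\mathcal H|_X$ is ample. The graded ring $R=\bigoplus_{l\geq0}H^0(\mathfrak X,\mathcal H^l)$ is a domain. The $I$-adic filtration gives
$$\dim R_l\leq\sum_{j\geq0}h^0(X,H^l\otimes N^{-j}).$$
Since $N\cdot H^{d-1}>0$, only $O(l)$ terms are nonzero. Some power $N^e$ with $e>0$ has a nonzero section. So each term is at most
$$\max_{0\leq j<e}h^0(X,H^l\otimes N^{-j})=O(l^d).$$
Hence $\dim R_l=O(l^{d+1})$.

(2) Let $S$ be the integral closure of $\mathbf C[s_0,\dots,s_r]\subset R$ in its field of fractions. It is a finitely generated graded algebra. We claim that $S\subset R$.

A homogeneous element of $S$ is a quotient $P/Q$ of homogeneous elements of $R$. In a local trivialisation it is a Laurent series in $t$ whose coefficients are meromorphic functions on $X$. At each point $x$ it is integral over the normal ring $\widehat{\mathcal O}_{X,x}[[t]]$, so it belongs to this ring.

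Thus no negative power of $t$ occurs, and all coefficients lie in $\widehat{\mathcal O}_{X,x}$. A meromorphic germ which lies in $\widehat{\mathcal O}_{X,x}$ is holomorphic, by faithful flatness. This proves the claim.

(3) So $Y_0={\rm Proj}\,S$ is a normal projective variety of dimension at most $d+1$, and $\phi$ factors as $\mathfrak X\to Y_0\to\mathbf P^r$. The first map embeds $X_2$. Hence for each $x\in X$ the homomorphism
$$\widehat{\mathcal O}_{Y_0,x}\to\widehat{\mathcal O}_{X,x}[[t]]$$
is surjective. Its source is a domain of dimension at most $d+1$, because $Y_0$ is normal. Its target has dimension $d+1$. So it is an isomorphism.

Therefore $Y_0$ is smooth along $X$, with completion $\mathfrak X$. Let $Y$ be a resolution of $Y_0$ which is an isomorphism over the regular part. ∎

**Proof of 8.2.** Apply 8.3 to the graph morphism $\widehat Y\to Y\times W\subset\mathbf P^r$. We get an algebraization $Y'$ of $\widehat Y$ with a morphism to $\mathbf P^r$. Its image lies in $Y\times W$, since the equations of $Y\times W$ vanish on the completion.

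The projection $\pi:Y'\to Y$ is an isomorphism on the completions. So $\pi$ is generically finite and étale along $X$, and $X$ is a connected component of $\pi^{-1}(X)$. By 1.5(2), $\pi^{-1}(X)=X$. Hence $\pi$ is an isomorphism over a neighbourhood of $X$. The required map is $\pi^{-1}$ followed by the projection to $W$. ∎

**Proof of 8.1.** Put $N=K_X$ and $\mathcal L=I^{-1}$. Then $\mathcal L^{k-1}\subset\mathcal L^k$, with quotient $N^k$. By 8.3 it is enough to construct a morphism $\mathfrak X\to\mathbf P^r$ which embeds $X_2$.

(1) Let $A$ be the $(d+2)$-nd power of a very ample line bundle on $X$. For $k\geq1$ the bundle $A\otimes N^k$ is very ample [La04, 1.8.23], and $H^1(X,A\otimes N^k)=0$ by Kodaira's theorem.

The obstruction to extending a line bundle from $X_m$ to $X_{m+1}$ lies in $H^2(X,N^{-m})$. This group vanishes by (V1). So $A$ extends to a line bundle $\mathcal A$ on $\mathfrak X$.

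(2) *There is an integer $a_0\leq0$ such that $H^1(X,A\otimes N^k)=0$ for all $k<a_0$.* Indeed, this group is dual to $H^{d-1}(X,A^{-1}\otimes N^{1-k})$. Let $f:X\to B$ be the Iitaka fibration, with $N^e=f^*\mathcal O_B(1)$ and $\mathcal O_B(1)$ ample. Write $1-k=j+el$ with $0\leq j<e$. For large $l$, the Leray spectral sequence and Serre vanishing identify the dual group with
$$H^0\big(B,\;R^{d-1}f_*(A^{-1}\otimes N^j)\otimes\mathcal O_B(l)\big).$$
This is zero, since all fibres of $f$ have dimension at most $d-2$.

(3) *For large $k$ the restriction map $H^0(\mathfrak X,\mathcal A\otimes\mathcal L^k)\to H^0(X,A\otimes N^k)$ is surjective.* For $a\leq k$ put
$$Q_{a,k}=(\mathcal A\otimes\mathcal L^k)/(\mathcal A\otimes\mathcal L^{a-1}).$$
This is a coherent sheaf on the compact complex space $X_{k-a+1}$, so its cohomology is finite dimensional. Consider the exact sequence
$$0\to Q_{a_0,k-1}\to Q_{a_0,k}\to A\otimes N^k\to0.$$
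By (1), the maps $H^1(Q_{a_0,k-1})\to H^1(Q_{a_0,k})$ are surjective for all $k\geq1$. The dimensions can drop only finitely often, so these maps are bijective for large $k$. For such $k$, every section of $A\otimes N^k$ lifts to $Q_{a_0,k}$.

For $a\leq a_0$, the kernel of $Q_{a-1,k}\to Q_{a,k}$ is $A\otimes N^{a-1}$, whose $H^1$ vanishes by (2). So the section lifts successively to all $Q_{a,k}$, and hence to their inverse limit $\mathcal A\otimes\mathcal L^k$.

(4) Fix $k\geq 2$ such that (3) holds for both $k$ and $k-1$. Let $\tau$ be the canonical section of $\mathcal L$, which vanishes to first order along $X$. Take lifts of a basis of $H^0(X,A\otimes N^k)$, together with the products of $\tau$ with lifts of a basis of $H^0(X,A\otimes N^{k-1})$.

All of these are sections of $\mathcal A\otimes\mathcal L^k$. The first group embeds $X$. The second vanishes on $X$ and separates the normal direction at every point. So together they define a morphism $\mathfrak X\to\mathbf P^r$ which embeds $X_2$. ∎

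## References

[Ab21] Abugaliev, R.: Characteristic foliation on hypersurfaces with positive Beauville–Bogomolov–Fujiki square. arXiv:2102.02799

[ABS17] Arbarello, E.; Bruno, A.; Sernesi, E.: On hyperplane sections of K3 surfaces. Algebr. Geom. 4, 562–596 (2017)

[AC17] Amerik, E.; Campana, F.: Characteristic foliation on non-uniruled smooth divisors on hyperkähler manifolds. J. London Math. Soc. 95, 115–127 (2017)

[BCHM10] Birkar, C.; Cascini, P.; Hacon, C.; McKernan, J.: Existence of minimal models for varieties of log general type. J. Amer. Math. Soc. 23, 405–468 (2010)

[Be00] Beauville, A.: Symplectic singularities. Invent. Math. 139, 541–549 (2000)

[CP00] Campana, F.; Peternell, T.: Holomorphic 2-forms on complex threefolds. J. Algebraic Geom. 9, 223–264 (2000); arXiv:math/9803121

[EV92] Esnault, H.; Viehweg, E.: Lectures on vanishing theorems. Birkhäuser 1992

[Fu11] Fujino, O.: Semi-stable minimal model program for varieties with trivial canonical divisor. Proc. Japan Acad. Ser. A 87, 25–30 (2011)

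[Go82] Gotay, M.: On coisotropic imbeddings of presymplectic manifolds. Proc. Amer. Math. Soc. 84, 111–114 (1982)

[Ha68] Hartshorne, R.: Cohomological dimension of algebraic varieties. Ann. Math. 88, 403–450 (1968)

[HM68] Hironaka, H.; Matsumura, H.: Formal functions and formal embeddings. J. Math. Soc. Japan 20, 52–82 (1968)

[HP19] Höring, A.; Peternell, T.: Algebraic integrability of foliations with numerically trivial canonical bundle. Invent. Math. 216, 395–419 (2019)

[HS21] Hao, F.; Schreieder, S.: Holomorphic one-forms without zeros on threefolds. Geom. Topol. 25, 409–444 (2021); arXiv:1906.07606

[HV10] Hwang, J.-M.; Viehweg, E.: Characteristic foliation on a hypersurface of general type in a projective symplectic manifold. Compositio Math. 146, 497–506 (2010)

[Ka81] Kawamata, Y.: Characterization of abelian varieties. Compositio Math. 43, 253–276 (1981)

[Ko86] Kollár, J.: Higher direct images of dualizing sheaves I. Ann. Math. 123, 11–42 (1986)

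[Ko07] Kollár, J.: Lectures on resolution of singularities. Ann. of Math. Studies 166, Princeton 2007

[KST07] Kebekus, S.; Solá Conde, L.; Toma, M.: Rationally connected foliations after Bogomolov and McQuillan. J. Algebraic Geom. 16, 65–81 (2007)

[La04] Lazarsfeld, R.: Positivity in algebraic geometry I. Springer 2004

[LZ05] Luo, T.; Zhang, Q.: Holomorphic forms on threefolds. Contemp. Math. 386, 87–94 (2005); arXiv:math/0304022

[Ma00] Matsushita, D.: Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds. Math. Res. Lett. 7, 389–391 (2000)

[Na01] Namikawa, Y.: A note on symplectic singularities. arXiv:math/0101028

[OAI26] OpenAI: Log abundance in characteristic zero. Preprint, September 2026

[PS14] Popa, M.; Schnell, C.: Kodaira dimension and zeros of holomorphic one-forms. Ann. Math. 179, 1109–1120 (2014)

[So76] Sommese, A. J.: On manifolds that cannot be ample divisors. Math. Ann. 221, 55–72 (1976)

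[Ta11] Tankeev, S. G.: On the standard conjecture of Lefschetz type for complex projective threefolds. II. Izv. Math. 75, 1047–1062 (2011)
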